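# Faster Fourier and Schur transforms for the symmetric group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Fourier transform on the symmetric group $\mathfrak S_n$ can be computed exactly with $O(n^{3/2}\log n\cdot n!)$ arithmetic operations. This improves Maslen's 1998 bound $O(n^2\,n!)$. We also implement the quantum Fourier transform over $\mathfrak S_n$ with $\tilde O(n^2)$ gates in depth $\tilde O(n)$, where the best previous gate count was $\tilde O(n^{5/2})$. Finally, we implement the Schur transform on $n$ qudits of dimension $d$ with $\tilde O(\min(n^2,nd^2))$ gates.

## 1. Introduction

Let $\rho_\lambda$ be Young's orthogonal representation on the space $V_\lambda$, whose basis $u_T$ is indexed by the $f^\lambda$ standard tableaux of shape $\lambda$. Put $H(\lambda)=|\lambda|!/f^\lambda$. The Fourier transform sends $\varphi:\mathfrak S_n\to\mathbb C$ to the matrices $\sum_g\varphi(g)\rho_\lambda(g)$. Up to a rescaling of the outputs, it is the orthogonal matrix

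$$F_n|g\rangle=\sum_{\lambda\vdash n}\ \sum_{S,R}H(\lambda)^{-1/2}\rho_\lambda(g)_{S,R}\,|S,R\rangle .$$

### Previous results

*Classical transform.* Fast algorithms were found by Clausen [Cl], who obtained $O(n^3\,n!)$ operations, and by Diaconis and Rockmore [DR]. Maslen [Ma] obtained $O(n^2\,n!)$. To our knowledge, it has been open since then whether $o(n^2\,n!)$ operations suffice. For $\mathfrak S_{n-k}$-invariant functions, Clausen and Hühne [CH] obtained $c_k\,n!/(n-k)!$ operations, with $c_k$ depending only on $k$.

*Quantum Fourier transform.* Beals [Be] gave the first polynomial-size circuit, and Kawano and Sekigawa [KS] gave another. Bruinsma, Grinko and Ozols [BGO] showed that these approaches yield $\tilde O(n^3)$ and $\tilde O(n^{7/2})$ gates respectively, both in depth $\tilde O(n^3)$. The best previous gate count is $\tilde O(n^{5/2})$ [Q26].

*Schur transform.* The circuit of Bacon, Chuang and Harrow [BCH] uses $\tilde O(nd^4)$ gates [Ng]. Krovi's circuit [Kr], as corrected by Burchardt et al. [Bu], uses $\tilde O(n^4)$ gates. It calls $F_n$, so substituting the recent Fourier circuits could lower this to $\tilde O(n^{5/2})$ at best.

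### New results

Classically we use the usual model: we count additions and multiplications by precomputed complex constants in a straight-line program.

**Theorem 1.** For $n\ge2$, the Fourier transform on $\mathfrak S_n$ and its inverse, in Young's orthogonal or seminormal form, can be computed exactly with $O(n^{3/2}\log n\cdot n!)$ operations. For right $\mathfrak S_{n-k}$-invariant functions, $O(k^{3/2}\log^2(2k)\cdot n!/(n-k)!)$ operations suffice, uniformly for $1\le k\le n$.

Quantum circuits consist of one- and two-qubit gates on arbitrary qubits, with no quantum RAM. A circuit $U$ implements an isometry $W$ with error $\varepsilon$ if
$$\|U(\psi\otimes|0\rangle)-W\psi\otimes|0\rangle\|\le\varepsilon$$
for every unit vector $\psi$ in the domain of $W$. The notation $\tilde O$ hides powers of $\log(n/\varepsilon)$, and in Theorem 3 also powers of $\log d$.

**Theorem 2.** $F_n$ can be implemented with error $\varepsilon$ using $\tilde O(n^2)$ gates, depth $\tilde O(n)$ and $\tilde O(n)$ qubits.

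**Theorem 3.** The Schur transform on $(\mathbb C^d)^{\otimes n}$ can be implemented with error $\varepsilon$ using $\tilde O(\min(n^2,nd^2))$ gates.

We prove no lower bounds. In particular, whether $O(n!\log n!)$ classical operations suffice remains open.

### Method and credit

Armon and Halverson [AH] apply a word in the adjacent transpositions to a seminormal basis vector and expand the result over subpaths. At each letter the tableau either moves, or waits with weight equal to the reciprocal of a difference of contents. They use this to compute a change of basis.

Young's orthogonal form gives a similar expansion for coset representatives. After a rescaling, every move has weight 1, and the waits assemble into orthogonal Cauchy matrices. This factors $F_n$ over the cells of one of Fomin's growth diagrams [Fo].

We do not claim the existence of a local factorization as new. One underlies [KS], and [BGO] derive it from Mackey theory. Iglesias and Natale [IN] use Robinson–Schensted insertion in a related way for the Johnson graph. The improvements come from three further facts.

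1. There are exactly $n\cdot n!$ Cauchy blocks, and they reduce to Toeplitz matrices of average order $O(\sqrt n)$ (Section 4).
2. An orthogonal Cauchy matrix has a quantum circuit of polylogarithmic size, given access to certain power sums (Section 5).
3. These power sums can be supplied to $n$ cells at once with $\tilde O(n)$ gates (Section 6).

## 2. Orthogonal Cauchy matrices

An *interlacing pair* consists of sets of integers $X=\{x_0,\dots,x_r\}$ and $Y=\{y_1,\dots,y_r\}$ with $x_0<y_1<x_1<\dots<y_r<x_r$. Define $p_x$ and $q_y$ by the partial fraction expansions

$$G(z)=\frac{\prod_{y}(z-y)}{\prod_{x}(z-x)}=\sum_{x}\frac{p_x}{z-x},\qquad \frac1{G(z)}=z-m-\sum_y\frac{q_y}{z-y},\tag{1}$$

where $m=\sum_{x\in X}x-\sum_{y\in Y}y$. Interlacing gives $p_x>0$. The behaviour of $G$ at infinity and at its zeros gives

$$\sum_xp_x=1,\qquad \sum_x\frac{p_x}{x-y}=0,\qquad \sum_x\frac{p_x}{(x-y)^2}=-G'(y)=\frac1{q_y}.\tag{2}$$

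Let $C$ be the square matrix with rows $X$, columns $Y\cup\{*\}$ and entries

$$C_{x,*}=\sqrt{p_x},\qquad C_{x,y}=\frac{\sqrt{p_xq_y}}{x-y}.\tag{3}$$

It is orthogonal. Indeed, by (2) its columns are unit vectors and column $*$ is orthogonal to the others. Columns $y\ne y'$ are orthogonal by (2) and the partial fraction expansion of $1/((x-y)(x-y'))$.

The *content* of a box is its column index minus its row index. For a partition $\mu$, the contents $X(\mu)$ of its addable boxes and $Y(\mu)$ of its removable boxes interlace. Write $G_\mu$, $p_x(\mu)$, $q_y(\mu)$ and $C^\mu$ for the associated objects. Write $\mu+x$ for $\mu$ with the box of content $x$ added, and $\mu\lessdot\mu+x$. We use Kerov's form of the hook formula [Ke]:

$$p_x(\mu)=H(\mu)/H(\mu+x).\tag{4}$$

Adding a box of content $y$ moves $y$ from $X$ to $Y$, and each of $y\pm1$ either leaves $Y$ or enters $X$. Hence

$$G_\varnothing(z)=\frac1z,\qquad G_{\kappa+y}(z)=G_\kappa(z)\,\frac{(z-y)^2}{(z-y)^2-1}.\tag{5}$$

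View a standard tableau as a chain $T_0\lessdot T_1\lessdot\cdots$ of partitions. In Young's orthogonal form, $s_j=(j,j+1)$ changes only $T_j$. Suppose that $(T_{j-1},T_j,T_{j+1})=(\kappa,\mu,\lambda)$, with $\mu=\kappa+y$ and $\lambda=\mu+x$. For $\kappa\lessdot\nu\lessdot\lambda$, the chain with $\nu$ in place of $\mu$ has the following coefficient in $s_ju_T$:

$$w(\kappa,\mu,\nu,\lambda)=\begin{cases}1/(x-y),&\nu=\mu\quad\text{(wait)},\\[2pt] \sqrt{1-(x-y)^{-2}},&\nu\ne\mu\quad\text{(move)}.\end{cases}$$

**Lemma 4.** We have
$$\sqrt{\frac{H(\mu)H(\nu)}{H(\kappa)H(\lambda)}}\;w(\kappa,\mu,\nu,\lambda)=\begin{cases}C^\mu_{x,y},&\nu=\mu,\\ 1,&\nu\neq\mu.\end{cases}$$

*Proof.* By (5), $G_\mu'(y)=-p_y(\kappa)$. So $q_y(\mu)=H(\mu)/H(\kappa)$ by (2) and (4), which gives the first case.

If $\nu\ne\mu$, then $\nu=\kappa+x$ and $|x-y|\ge2$. Taking residues at $x$ in (5) gives
$$\frac{H(\mu)}{H(\lambda)}=\frac{H(\kappa)}{H(\nu)}\cdot\frac1{1-(x-y)^{-2}}.\qquad\square$$

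## 3. Factoring the Fourier transform

Consider the grid of cells $(a,b)\in[n]^2$. Cell $(a,b)$ lies in row $a$ and column $b$, and has opposite corners $(a-1,b-1)$ and $(a,b)$.

Let $D$ be a set of cells that is closed under decreasing either coordinate. Its *cut* is the lattice path from $(n,0)$ to $(0,n)$ separating $D$ from the other cells. The cut has one edge across each row and one across each column.

A *configuration* for $D$ assigns a partition to each vertex of the cut, with $\varnothing$ at both ends, and marks some cells outside $D$. Every row and every column must satisfy one of two conditions.

- It contains exactly one mark, and the ends of its edge carry the same partition. We call the edge *blank*.
- It contains no mark, and the partition at the end of its edge with the larger coordinate is obtained from the other by adding a box. We label the edge by the content of that box.

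For $D=\varnothing$, configurations are permutations $g$, with marks at $(g(b),b)$. For $D=[n]^2$, they are pairs $(S,R)$ of standard tableaux of equal shape. Here $S$ is read along the row edges and $R$ along the column edges.

Suppose that $(a,b)$ can be added to $D$. Let $\kappa,\mu,\nu$ be the partitions at $(a-1,b-1)$, $(a,b-1)$ and $(a-1,b)$. The *cell operator* replaces $\kappa$ by a partition $\lambda$ at $(a,b)$ as follows.

- If the cell is marked, then $\kappa=\mu=\nu$. Erase the mark and take $\lambda=\mu+x$ with coefficient $C^\mu_{x,*}$.
- If $\mu=\nu=\kappa+y$, take $\lambda=\mu+x$ with coefficient $C^\mu_{x,y}$.
- Otherwise take $\lambda=\mu\cup\nu$ with coefficient 1.

Call the cell *active* in the first two cases. In the third case no mark or edge label changes. That case is a bijection onto the new configurations that do not satisfy $\mu=\nu\ne\lambda$, with inverse $\kappa=\mu\cap\nu$.

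Group the active configurations by all their data except $\kappa$ and the mark in the cell. Each group is indexed by $Y(\mu)\cup\{*\}$, and its outputs are indexed by $X(\mu)$. Thus the cell operator is a direct sum of a relabelling of coordinates and of *blocks* $C^\mu$.

If two cells can both be added to $D$, neither operator changes data read by the other, so they commute. The product of all $n^2$ cell operators is therefore the same for every admissible order.

**Proposition 5.** The product of the cell operators is $F_n$.

*Proof.* Start from $g$ and add the cells column by column. Let $g_b\in\mathfrak S_b$ have the same relative order as $g(1),\dots,g(b)$. After $b$ columns, a configuration consists of the remaining marks and a pair $(S,R)$ of standard tableaux of some shape $\lambda\vdash b$, where blank edges are omitted in reading $S$. We show by induction that the coefficient of $(S,R)$ is $H(\lambda)^{-1/2}\rho_\lambda(g_b)_{S,R}$. The case $b=0$ is trivial.

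Let $i=g_b(b)$ and $\tau=s_is_{i+1}\cdots s_{b-1}$, so that $g_b=\tau g_{b-1}$. Let $T$ be a standard tableau with $b-1$ boxes, and let $T^\lambda$ be its extension to the shape $\lambda$.

Expand $\tau u_{T^\lambda}$ over subpaths (cf. [AH, §4]). The letters $s_{b-1},\dots,s_i$ act on different levels of the chain, so at most one subpath ends at $S$. It exists exactly when $S_j=T_j$ for $j<i$ and $T_j\lessdot S_{j+1}$ for $i\le j<b$. In that case

$$\rho_\lambda(\tau)_{S,T^\lambda}=\prod_{j=i}^{b-1}w(T_{j-1},T_j,S_j,S_{j+1}).$$

The same conditions describe when column $b$ can turn $T$ into $S$. The marked cell contributes $\sqrt{H(T_{i-1})/H(S_i)}$, by (4). For $j\ge i$, the cell in the row of the $j$th box of $T$ has corners $T_{j-1},T_j,S_j,S_{j+1}$, and its contribution is given by Lemma 4. All other cells contribute 1.

The factors of $H$ telescope, so the coefficient of the transition from $T$ to $S$ is

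$$\sqrt{H(T_{b-1})/H(\lambda)}\;\rho_\lambda(\tau)_{S,T^\lambda}.$$

Let $R^-$ be $R$ without its last box. Young's form is block diagonal on $\mathfrak S_{b-1}$, so

$$\rho_\lambda(g_b)_{S,R}=\sum_T\rho_\lambda(\tau)_{S,T^\lambda}\,\rho_{R_{b-1}}(g_{b-1})_{T,R^-},$$

where $T$ has shape $R_{b-1}$. This completes the induction. $\square$

## 4. Proof of Theorem 1

Apply the cell operators column by column. Relabelling coordinates involves no arithmetic, so only the blocks have a cost.

**Cost of a block.** The contents in $X(\mu)\cup Y(\mu)$ lie in an interval of $\ell_\mu=\mu_1+\mu_1'+1\le n+1$ integers, where $\mu_1'$ is the number of rows of $\mu$. By (3), applying $C^\mu$ requires two diagonal scalings, the addition of input $*$ to each coordinate, and multiplication by the matrix $(1/(x-y))$.

The last matrix is a submatrix of the $\ell_\mu\times\ell_\mu$ Toeplitz matrix with those entries off the diagonal and zeros on it. Embed this in a circulant matrix and use the ordinary FFT. The block then costs $O(\ell_\mu\log n)$ operations.

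**Counting blocks.** Each block has exactly one input in which its cell is marked. Before column $b$ reaches its mark, its edge is blank, so its cells are inactive and act bijectively. Hence the blocks in column $b$ are in bijection with the configurations at the start of that column. There are $n!$ of these, because all cell operators are square matrices.

Such a configuration consists of the remaining marks and a pair $(T,R)$ of some shape $\lambda\vdash b-1$. Its block is $C^\mu$ with $\mu=T_{i-1}\subseteq\lambda$, so $\ell_\mu\le\lambda_1+\lambda_1'+1$.

For fixed marks, $(T,R)$ ranges over all pairs of equal shape. By Schensted's theorem, $\lambda_1$ is then distributed as the length of the longest increasing subsequence of a uniform permutation of $b-1$ letters. Therefore

$$\Pr(\lambda_1\ge t)\le\binom nt\frac1{t!}\le\Big(\frac{e^2n}{t^2}\Big)^t.$$

Taking $t=\lceil2e\sqrt n\rceil$ gives $\mathbb E\lambda_1\le t+n4^{-t}=O(\sqrt n)$. The same holds for $\lambda_1'$ by transposition.

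Each column thus costs $O(\sqrt n\log n\cdot n!)$, which proves the bound for $F_n$. For the inverse, apply the transposed blocks in reverse order. The seminormal and orthogonal forms are conjugate by a diagonal matrix [AH, §7]. Passing to either unnormalized transform therefore costs $n!$ further multiplications.

**Invariant functions.** Put $N=n!/(n-k)!$. A right $\mathfrak S_{n-k}$-invariant function depends only on the marks in the last $k$ columns. After $n-k$ columns, its image is supported on the $N$ configurations in which $T$ and $R$ have one row. Its values there are $\sqrt{(n-k)!}$ times the input values, so we may start at this cut.

Later cells do not change the first $n-k$ steps of $R$. We may therefore keep only those configurations in which these steps form one row, and there are $N$ of them on every later cut. The bijection above now gives $kN$ blocks.

Each block has a shape with at most $k$ boxes below the first row, so it has order $r=O(\sqrt k)$. A Cauchy matrix of order $r$ can be applied with $O(r\log^2(2r))$ operations [Ge]. This gives the second bound. $\square$

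## 5. A quantum circuit for a Cauchy block

We use the following standard facts.

- Errors add under composition.
- A Boolean circuit can be made reversible, with its workspace erased, at constant overhead in size and logarithmic overhead in depth. An injective map can be computed in place given circuits for it and its inverse.
- Arithmetic, elementary functions and rotations by computed angles cost $\operatorname{poly}(B)$ gates at $B$ bits of precision.
- If sums of weights $\omega_u$ over dyadic intervals can be computed, then the normalized state proportional to $\sum_u\sqrt{\omega_u}|u\rangle$ can be prepared with one computed rotation per bit [GRu].

Let $N=2^L\ge2$. A *dyadic interval* is a set of integers $[j2^\ell,(j+1)2^\ell)\subseteq[0,N)$. For an interlacing pair in $[0,N)$, put $\sigma=1_X-1_Y$ and

$$M(I,k)=\sum_{u\in I}\sigma(u)u^k .$$

The *moment oracle* of order $K$ maps $|I,k,z\rangle$ to $|I,k,z\oplus M(I,k)\rangle$, for dyadic $I$ and $0\le k\le K$.

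**Proposition 6.** For $0<\delta<1/2$ there is a circuit, depending only on $N$ and $\delta$, that implements $C$ with error $\delta$ for every interlacing pair in $[0,N)$. It uses $\operatorname{polylog}(N/\delta)$ gates and calls to the moment oracle of order $K=O(\log(N/\delta))$.

The proof uses multipole expansions [GRo] and a hierarchical block-encoding as in [NKL]. The weights $p_x$ and $q_y$ can be very uneven. Step 3 shows that orthogonality of $C$ alone controls the normalization.

*Proof.* **Step 1: evaluating $G$.** Let $z=h+\mathrm it$, with $t$ real and $h\in\{-\frac12,\frac12,\dots,N-\frac12\}$. Let $c$ denote the mean of the elements of a dyadic interval $I$. Call $I$ *good* if $|u-c|\le|h-c|/2$ for all $u\in I$.

Singletons are good. A bad interval has $|h-c|<|I|$, so at most two intervals of each length are bad. The maximal good intervals therefore partition $[0,N)$ into $O(L)$ parts. On each part,

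$$\prod_{u\in I}(z-u)^{-\sigma(u)}=(z-c)^{-M(I,0)}\exp\Big(\sum_{k\ge1}\frac{\sum_{u\in I}\sigma(u)(u-c)^k}{k(z-c)^k}\Big).$$

The numerators are obtained exactly from the moments by the binomial theorem. Truncating all the series at $k=K$ changes the total exponent by at most $N2^{-K}$. Thus, for $K\ge L$, we obtain $G(z)$ and $1/G(z)$ with relative error $O(N2^{-K})$ from $O(LK)$ oracle calls.

**Step 2: summing the weights.** Let $\omega$ be $p$ or $q$, extended by zero to $[0,N)$. By (2), $q_y\le N^2$, so $\sum_u\omega_u\le N^3$. By (1), the function $\Phi(z)=\sum_u\omega_u/(z-u)$ equals $G(z)$ or $z-m-1/G(z)$, where $m=M([0,N),1)$. So Step 1 evaluates $\Phi$.

Let $\Lambda$ be a positive integer and $t_j=e^{j/\Lambda}$. For real $v$ with $\frac12\le|v|\le N$,

$$\frac2{\pi\Lambda}\sum_{|j|\le\Lambda^2}\operatorname{Re}\frac{t_j}{v+\mathrm it_j}
=\frac{\operatorname{sgn}v}{\pi\Lambda}\sum_{|j|\le\Lambda^2}\operatorname{sech}\Big(\frac j\Lambda-\ln|v|\Big)
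=\operatorname{sgn}v+O(Ne^{-\Lambda}).\tag{6}$$

For the last equality, recall that $\int\operatorname{sech}(s)e^{-\mathrm i\xi s}ds=\pi\operatorname{sech}(\pi\xi/2)$. By Poisson summation, the sum over all $j\in\mathbb Z$, divided by $\pi\Lambda$, differs from 1 by at most $2\sum_{k\ge1}\operatorname{sech}(\pi^2k\Lambda)$. The omitted terms contribute $O(Ne^{-\Lambda})$, since $\operatorname{sech}s\le2e^{-|s|}$.

Put $v=h-u$ in (6), multiply by $\omega_u$, and sum over $u$. This expresses $\sum_u\omega_u\operatorname{sgn}(h-u)$ through the values $\Phi(h+\mathrm it_j)$, with error $O(N^4e^{-\Lambda})$. Half the difference between these sums at $h=s-\frac12$ and $h=-\frac12$ is $\sum_{u<s}\omega_u$.

The coefficients used, and the values of $|G|^{\pm1}$ at these points, are $O(e^\Lambda+N^3)$. Let $\gamma$ be a small power of $1/2$, and choose $\Lambda$ and then $K$ as large enough multiples of $\log(N/\gamma)$. We obtain a deterministic algorithm of cost $\operatorname{polylog}(N/\gamma)$ that returns a number $\Omega(s)$ within $\gamma$ of $\sum_{u<s}\omega_u$.

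Define $\tilde\omega_u=\Omega(u+1)-\Omega(u)+3\gamma$. Then
$$\omega_u+\gamma\le\tilde\omega_u\le\omega_u+5\gamma,$$
and the interval sums $\tilde\omega(I)$ can be computed exactly by telescoping.

Define $\tilde C$ by (3) with the weights $\tilde p,\tilde q$, on rows $[0,N)$ and columns $[0,N)\cup\{*\}$, and set $\tilde C_{x,x}=0$. Extend $C$ by zeros. Corresponding entries differ by $O(N\sqrt\gamma)$, so

$$\|\tilde C-C\|=O(N^2\sqrt\gamma).\tag{7}$$

We take $\gamma$ small enough that $\|\tilde C\|\le2$.

**Step 3: encoding $\tilde C$ in a unitary.** Partition the pairs $x\ne y$ into rectangles $I\times J$ as follows. If $|x-y|=1$, use $\{x\}\times\{y\}$. Otherwise, use the unique dyadic intervals $I\ni x$ and $J\ni y$ of equal length that are neither equal nor adjacent, but whose parents are equal or adjacent.

Each rectangle has $|I|=|J|=2^\ell$ and $I=J+e2^\ell$ with $1\le|e|\le3$. Call $(\ell,e)$ its *type*. There are $O(L)$ types. Rectangles of one type have disjoint row sets and disjoint column sets. On each rectangle, $x-y$ has constant sign, and $|x-y|$ varies by a factor of at most 3.

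Consider the unit vectors $\alpha_I(x)=\sqrt{\tilde p_x/\tilde p(I)}$ and $\beta_J(y)=\sqrt{\tilde q_y/\tilde q(J)}$, supported on $I$ and $J$. Since the sign is constant,

$$2\ge|\alpha_I^{\mathsf T}\tilde C\beta_J|\ge\frac{\sqrt{\tilde p(I)\tilde q(J)}}{\max_{I\times J}|x-y|}.$$

It follows that on $I\times J$,

$$\tilde C_{x,y}=6\,\alpha_I(x)\,\theta(x,y)\,\beta_J(y),\qquad \theta(x,y)=\frac{\sqrt{\tilde p(I)\tilde q(J)}}{6(x-y)}\in[-1,1].\tag{8}$$

Treat column $*$ as one more type, with $I=[0,N)$, $\beta_J=|*\rangle$ and $\theta=\sqrt{\tilde p(I)}/6\le1$.

For a fixed type, act on $|y\rangle|0\rangle$ as follows. If $y$ belongs to no rectangle of that type, set a flag to 1. Otherwise:

1. Prepare $\alpha_I$ in the second register, computing $I$ from $y$.
2. Rotate a fresh qubit so that its $|0\rangle$ amplitude is $\theta(x,y)$.
3. Apply the inverse preparation of $\beta_J$ to the first register, computing $J$ from $x$.
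4. Swap the two registers.

By (8), projecting all ancillas onto zero gives the part of $\tilde C/6$ of this type.

Pad the number of types to a power of two $A=O(L)$, using empty types. Prepare a uniform superposition of types, apply the corresponding circuit, and undo the preparation. The block with all ancillas zero is now $\tilde C/(6A)$.

**Step 4: amplification.** Choose an odd $k=O(A)$ with $\sin(\pi/2k)\le1/(6A)$. One more rotation gives a circuit $U$ whose block is $\sin(\pi/2k)\tilde C$, up to rounding.

We use robust oblivious amplitude amplification [GSLW], which states the following. Let $\Pi,\Pi'$ be orthogonal projectors, let $W:\operatorname{im}\Pi\to\operatorname{im}\Pi'$ be an isometry, and let $k$ be odd. Suppose that
$$\|\Pi'U\psi-\sin(\pi/2k)W\psi\|\le\eta$$
for all unit $\psi\in\operatorname{im}\Pi$. Then $O(k)$ uses of $U^{\pm1}$, of single-qubit gates and of NOT gates controlled by the projectors give a circuit $U'$ with $\|\Pi'U'\psi-W\psi\|=O(k\eta)$. Since $U'$ is unitary, this implies $\|U'\psi-W\psi\|=O(\sqrt{k\eta})$.

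Take $W=C$. Let $\Pi'$ test that the ancillas are zero, and let $\Pi$ also test that the index lies in $Y\cup\{*\}$. The oracle decides this, because $u\in Y$ exactly when $M(\{u\},0)=-1$. By (7), it suffices to take $\gamma$ and the rounding errors of size $(\delta/N)^{c_0}$ for a large constant $c_0$. $\square$

## 6. Proof of Theorem 2

**Encoding.** Use one register of $O(\log n)$ qubits for each row and each column. It holds the label of the corresponding edge of the cut. A blank column register also holds the row of its mark. These data determine the configuration, since the partitions can be recovered by walking along the cut.

Initially the column registers hold $g(1),\dots,g(n)$. At the end, the registers hold the content sequences of $S$ and $R$. The $k$th occurrence of content $c$ lies in row $k+\max(0,-c)$, and the $k$th box of row $r$ has content $k-r$. So sorting converts content sequences to and from Yamanouchi words with $\tilde O(n)$ gates.

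**Layers.** Apply the cells in the $2n-1$ layers on which $a+b$ is constant. The cells of one layer use disjoint pairs of registers. An inactive cell leaves its registers unchanged. Cell $(a,b)$ is active exactly when column $b$ points to row $a$, or the two registers hold the same content. A layer has three stages.

1. Each active cell sets a flag, moves its input $*$ or $y$ into a work register, and leaves both edge registers blank.
2. Each flagged cell applies $C^\mu$ to its work register.
3. Each flagged cell moves its output $x$ into both edge registers. The flag is then erased, since a cell was active exactly when its registers now hold the same content.

Stages 1 and 3 are reversible classical operations of polylogarithmic size per cell.

For stage 2, shift all contents by $n$, which does not change $C^\mu$. Take $N$ to be the least power of two above $2n$. Run the circuits of Proposition 6 in lockstep, each controlled by its flag. It remains to answer one oracle call from every cell simultaneously.

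**Answering the calls.** Walk along the cut from $(n,0)$. A labelled column edge adds a box, and a labelled row edge removes one. By (5), the function $\sigma$ of a cell's shape $\mu$ is, before the shift,

$$\sigma_\mu=1_{\{0\}}+\sum_{e\text{ before the cell}}\epsilon_e\big(1_{\{c_e-1\}}-2\cdot1_{\{c_e\}}+1_{\{c_e+1\}}\big).\tag{9}$$

Here $c_e$ is the label of $e$, and $\epsilon_e$ is $1$, $-1$ or $0$ for a labelled column edge, a labelled row edge or a blank edge.

The two edges of an active cell are consecutive on the cut, and their contributions cancel. So (9) remains valid for every cell of the layer after stage 1. During stage 2 the edge registers are only read.

Formula (9) gives a single list of at most $6n+1$ terms. Each term has a point $u$, an integer coefficient, and a position along the cut. A query $(I,k)$ asks for the sum of coefficient times $u^k$ over the earlier terms with $u\in I$.

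We answer all queries by sorting, in the manner of [B+]. For each $\ell\le L$ and $k\le K$:

1. Give each term the key $(\lfloor u/2^\ell\rfloor,\text{position})$ and the value coefficient times $u^k$.
2. Give each query the key $(\lfloor\min I/2^\ell\rfloor,\text{position})$ and the value 0.
3. Sort by key, compute prefix sums within each group with the same first key coordinate, and undo the sort.

Each query keeps the result for its own $\ell$ and $k$. Batcher's sorting network and a parallel prefix circuit do this in size $\tilde O(n)$ and polylogarithmic depth. Add the answers bitwise to the output registers and erase the workspace. This is an exact reversible computation, so it implements all the oracle calls in superposition.

**Cost and error.** A layer makes polylogarithmically many rounds of calls. It therefore uses $\tilde O(n)$ gates and qubits, in polylogarithmic depth.

For each fixed value of the edge registers and flags, stage 2 is a tensor product of at most $n$ circuits of error $\delta$. These values are preserved, so the error on any superposition of configurations is at most $n\delta$. Take $\delta=\varepsilon/(2n^2)$ and reuse the ancillas in all $2n-1$ layers. $\square$

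## 7. Proof of Theorem 3

A Schur transform is a unitary $(\mathbb C^d)^{\otimes n}\to\bigoplus_\lambda V_\lambda\otimes W_\lambda$ that intertwines the actions of $\mathfrak S_n\times U(d)$. The output bases are Young's basis and the Gelfand–Tsetlin basis, each determined up to phases by its chain of subgroups. The latter is indexed by semistandard tableaux $Q$ with entries in $[d]$. For every $a$, the vector $|Q\rangle$ has $U(a)$-type equal to the shape formed by the entries of $Q$ that are at most $a$.

### 7.1 The bound $\tilde O(n^2)$

We follow the outline of [Kr, Bu]. Besides Theorem 2, we need a fast circuit for its last step.

Let $v\in[d]^n$ be a weakly increasing word with stabilizer $\Gamma_v\subseteq\mathfrak S_n$. A standard tableau $R$ *lifts* a semistandard tableau $Q$ if replacing each entry $j$ by $v_j$ gives $Q$. Let $c_j$ be the content of $j$ in $R$, and define

$$\pi(R)=\frac1{|\Gamma_v|}\prod_{i<j,\ v_i=v_j}\Big(1+\frac1{c_j-c_i}\Big),\qquad \xi_Q=\sum_{R\text{ lifts }Q}\sqrt{\pi(R)}\,u_R .$$

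**Lemma 7.** As $Q$ ranges over the semistandard tableaux of shape $\lambda$ whose entries are the letters of $v$, the $\xi_Q$ form an orthonormal basis of the $\Gamma_v$-invariants of $V_\lambda$. The map $|Q\rangle\mapsto|v\rangle\otimes\xi_Q$ can be implemented with $\tilde O(n^2)$ gates.

*Proof.* The boxes of $Q$ with a given entry form a horizontal strip. Their contents are distinct, and two contents are consecutive only for adjacent boxes in one row.

Place $j=n,n-1,\dots,1$ in turn. Let $A$ be the set of contents of the unfilled boxes with $Q$-entry $v_j$. Choose $c_j=c\in A$ with probability

$$\frac1{|A|}\prod_{c'\in A\setminus\{c\}}\Big(1+\frac1{c-c'}\Big).\tag{10}$$

This is zero if $c+1\in A$ and positive otherwise. The probabilities sum to 1, because the residues of $\prod_{c'\in A}(1+1/(z-c'))$ sum to $|A|$. The process produces exactly the lifts $R$ of $Q$, each with probability $\pi(R)$. So the $\xi_Q$ are unit vectors, and their supports are disjoint.

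Suppose that $v_i=v_{i+1}$, and put $\Delta=c_{i+1}-c_i$. If $i$ and $i+1$ share a row of $R$, then $s_i$ fixes $u_R$. Otherwise $s_iR$ also lifts $Q$, and $\pi(s_iR)/\pi(R)=(\Delta-1)/(\Delta+1)$. The coefficient of $u_R$ in $s_i\xi_Q$ is then

$$\Delta^{-1}\sqrt{\pi(R)}+\sqrt{1-\Delta^{-2}}\sqrt{\pi(s_iR)}=\sqrt{\pi(R)}.$$

Thus $\xi_Q$ is invariant. By Young's rule, the number of tableaux $Q$ equals the dimension of the invariants.

For the circuit, run the process coherently. The set $A$ is a union of at most $\sqrt{2n}$ runs of consecutive integers, since the right ends of the runs lie in distinct rows and distinct columns. Sorting finds these runs with $\tilde O(n)$ gates.

Only a right end $c$ can be chosen. The product in (10) telescopes: the run $[\alpha,c]$ contributes $c-\alpha+1$, and every other run $[\alpha,\beta]$ contributes $(c-\alpha+1)/(c-\beta)$. So all the probabilities can be computed with $O(n)$ floating-point operations of polylogarithmic precision. Prepare $c_j$ and erase the table of probabilities.

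The $n$ steps cost $\tilde O(n^2)$ gates. Finally, compute $v$ from $Q$, and erase $Q$ using $v$ and $R$. $\square$

The Schur circuit has three steps. First, with $v$ the sorted rearrangement of the input word $w$, apply

$$|w\rangle\mapsto|v\rangle\otimes|\Gamma_v|^{-1/2}\sum_{g:\,gv=w}|g\rangle .$$

To do so, use a stable sort to replace $w$ by $(v,g_0)$, where $w=g_0v$ and $g_0$ is increasing on each block of $v$. Prepare a uniform superposition of $h\in\Gamma_v$ from the independent digits of its Lehmer code. Then replace $(g_0,h)$ by $g_0h$. Each classical conversion and its inverse costs $\tilde O(n^2)$ gates.

Second, apply $F_n$. By Lemma 7, the average of $\rho_\lambda$ over $\Gamma_v$ is $\sum_Q\xi_Q\xi_Q^{\mathsf T}$. Third, run the circuit of Lemma 7 backwards on $v$ and $R$. The resulting map is

$$|gv\rangle\longmapsto\sum_{\lambda,Q}\sqrt{|\Gamma_v|/H(\lambda)}\;\rho_\lambda(g)\xi_Q\otimes|Q\rangle.\tag{11}$$

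This is an $\mathfrak S_n$-equivariant isometry, and it is onto by Young's rule. By Schur–Weyl duality, $U(d)$ acts as $W_\lambda$ on the span of the $|Q\rangle$ of shape $\lambda$.

It remains to identify this basis. Fix $Q$ and $a$. Suppose that the entries of $Q$ that are at most $a$ form the shape $\kappa\vdash k$. Let $\phi_Q:(\mathbb C^d)^{\otimes n}\to V_\lambda$ be the $Q$-component of (11), and put
$$E=(\mathbb C^a)^{\otimes k}\otimes(\mathbb C^{d-a})^{\otimes(n-k)}.$$

The rearrangements of $v$ in $E$ are the words $gv$ with $g\in\mathfrak S_k\times\mathfrak S_{n-k}$. Every lift of $Q$ has $R_k=\kappa$, so $\phi_Q(E)$ has $\mathfrak S_k$-type $\kappa$. By Schur–Weyl duality for $(\mathbb C^a)^{\otimes k}$, the map $\phi_Q$ kills every $U(a)$-type in $E$ other than $\kappa$.

The same holds on each $\mathfrak S_n$-translate of $E$, and $\phi_Q$ vanishes on the orthogonal complement of their sum. So $|Q\rangle$ has $U(a)$-type $\kappa$, as required.

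### 7.2 The bound $\tilde O(nd^2)$

The circuit of [BCH] adds the $n$ qudits one at a time. Each addition passes once through the rows $k=1,\dots,d$ of a Gelfand–Tsetlin pattern, and does nothing while $k$ is less than the new letter.

At any other level $k$, the controls are the old row $(m_1,\dots,m_k)$ and the already updated row $(m'_1,\dots,m'_{k-1})$. The input is the position $j$ incremented in row $k-1$, or $*$ if the new letter is $k$. An orthogonal *reduced Wigner matrix* produces a position $i$, and $m_i$ is incremented. Apart from these matrices, each level costs $\tilde O(d)$ gates.

Put $x_i=m_i-i$ and $y_j=m_j'-j-1$, so that $x_1\ge y_1\ge x_2\ge\dots\ge x_k$. An index is admissible if the corresponding old or new pair of rows interlaces. For admissible indices, the entries are [VK, §18.2]

$$Z_{i,*}=\left|\frac{\prod_t(x_i-y_t)}{\prod_{s\ne i}(x_i-x_s)}\right|^{1/2},\qquad
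Z_{i,j}=\pm\left|\frac{\prod_{t\ne j}(x_i-y_t)\prod_{s\ne i}(y_j-x_s)}{\prod_{s\ne i}(x_i-x_s)\prod_{t\ne j}(y_j-y_t)}\right|^{1/2},$$

with sign $+$ exactly when $i\le j$.

If some $y_j=x_j$, then $m_j'=m_j+1$. Both the input and the output are forced to be $j$, and the matrix is $(1)$.

Otherwise, input $j$ and output $j+1$ are inadmissible exactly when $y_j=x_{j+1}$. Delete these coincident pairs, whose factors cancel in the formulas. What remains is an interlacing pair, and comparison with the residues in (1) shows that $Z$ is its matrix $C$.

All the points lie in $[-d,n]$. After a shift, the moment oracle can be computed by direct summation with $\tilde O(d)$ gates. Converting between indices and points also costs $\tilde O(d)$. By Proposition 6 with $\delta=\varepsilon/(2nd)$, each of the at most $nd$ reduced Wigner matrices costs $\tilde O(d)$ gates. The total is $\tilde O(nd^2)$, which completes the proof of Theorem 3. $\square$
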